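\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[H\"older equivalence for nilmanifolds and jet spaces]{The H\"older equivalence problem for\\ Carnot nilmanifolds and jet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked for the best H\"older exponent of a homeomorphism from a Riemannian manifold onto a Carnot-Carath\'eodory space. We show that for compact Carnot nilmanifolds, of any dimension and step, the only obstruction is one of volume. In the homotopy class of the identity, homeomorphisms and arbitrary maps have the same critical exponent, which is the reciprocal of a filling exponent. We deduce the exact local exponent of every jet space. For the Engel group it is $1/2$.
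\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The H\"older equivalence problem of Gromov \cite[\S 0.5]{Gr} asks how regular a Euclidean parametrization of a Carnot-Carath\'eodory space can be. Let $G$ be a Carnot group of dimension $n\geq2$ with Carnot-Carath\'eodory distance $d_c$. The problem is to find the supremum $\alpha(G)$ of those $\alpha$ for which there is a $C^\alpha$ homeomorphism from an open subset of $\R^n$ onto an open subset of $(G,d_c)$. If $G$ has step $s$ and Hausdorff dimension $Q$, then
\[ \frac1s\leq\alpha(G)\leq\frac{n-1}{Q-1}. \]
The lower bound comes from smooth charts. The upper bound is Gromov's, and further upper bounds are in \cite{Gr,Pa,BKP}.

Most of the later work concerns the Heisenberg groups. Le Donne and Z\"ust \cite{LZ} showed that a surface of exponent greater than $1/2$ in the first Heisenberg group has to be badly folded. Other obstructions are in \cite{Zu,HMS}. Wenger and Young \cite{WY} constructed maps of degree one onto that group with every exponent below $2/3$, but their maps are far from injective. Schikorra \cite{Sch} found embeddings of $(d+1)$-balls with exponents above $1/2$ in the Heisenberg groups of dimension $2d+1\geq7$. For general Carnot groups, the strongest existence result known to us is the extension theorem of \cite{WY} for maps from the plane.

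We treat all dimensions and steps. Denote by $\delta_\lambda$ the dilations of $G$, and by $d_R$ a left-invariant Riemannian distance. A \emph{Carnot nilmanifold} is a quotient $M=\Gamma\backslash G$ by a lattice with $\delta_2\Gamma\subset\Gamma$. Such a lattice exists whenever the Lie algebra has a graded basis with rational structure constants. Both distances descend to $M$. If $\lambda$ is a power of $2$, a \emph{$\lambda$-map} is a continuous map $F:G\to G$ such that
\[ F(\gamma x)=\delta_\lambda(\gamma)F(x)\qquad\text{for all }\gamma\in\Gamma,\ x\in G. \]

\begin{defi}[Volume exponent]
Fix a smooth triangulation $T$ of $M$ and lift it to $G$. The \emph{volume exponent} $\beta(M)$ is the infimum of those $\beta$ such that, for arbitrarily large $\lambda$, some piecewise smooth $\lambda$-map $F$ satisfies
\[ \vol_k(F|_\sigma)\leq\lambda^{k\beta}\qquad\text{for every $k$-simplex $\sigma$ of $T$, }1\leq k\leq n. \]
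\end{defi}

Here $\vol_k$ is the Riemannian volume, counted with multiplicity. To bound $\beta(M)$ is a filling problem, in which neither injectivity nor a modulus of continuity is required. Our main result is that this problem governs H\"older equivalence.

\begin{thm}\label{main}
Let $M=\Gamma\backslash G$ be a Carnot nilmanifold.
\begin{itemize}
\item[i)] If $\alpha<1/\beta(M)$, there is a $C^\alpha$ homeomorphism $(M,d_R)\to(M,d_c)$ that is homotopic to the identity and has a H\"older continuous inverse.
\item[ii)] If $\alpha>1/\beta(M)$, no $C^\alpha$ map $(M,d_R)\to(M,d_c)$ is homotopic to the identity.
\end{itemize}
\end{thm}

The homeomorphisms in i) lift to locally $C^\alpha$ homeomorphisms $\R^n\to G$, so $\alpha(G)\geq1/\beta(M)$. This solves the local problem for all the groups $J^m(\R^d,\R^p)$ of $m$-jets of maps $\R^d\to\R^p$. Let $w_1\geq\dots\geq w_n$ be the \emph{weights} of $G$: the number $i$ occurs in this list as many times as the dimension of the $i$-th layer.

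\begin{thm}\label{jets}
For $G=J^m(\R^d,\R^p)$ with $m,d,p\geq1$,
\[ \alpha(G)=\min_{0\leq j\leq n-d}\ \frac{d+j}{d+w_1+\dots+w_j}. \]
\end{thm}

Thus the Engel group $J^2(\R,\R)$ has exponent $1/2$, where smooth charts give $1/3$. The exponents of $J^3(\R,\R)$ and $J^2(\R^2,\R)$ are $3/8$ and $5/9$, strictly between the two classical bounds. The Heisenberg groups are the special case $m=p=1$, where the formula reads $(d+1)/(d+2)$.

Our third result shows that smooth charts are never optimal in the nonabelian groups under consideration.

\begin{thm}\label{universal}
If $G$ covers a Carnot nilmanifold, then
\begin{equation}\label{eq:universal}
\alpha(G)\geq\min_{1\leq k\leq n}\ \frac{k}{1+w_1+\dots+w_{k-1}}.
\end{equation}
In particular $\alpha(G)>1/s$ if $s\geq2$. Equality holds in \eqref{eq:universal} if the Lie algebra has a graded abelian ideal of codimension one.
\end{thm}

We make no claim at the critical exponent or for groups without lattices. We also do not decide whether $\alpha(G)=1/\beta(M)$ for every $G$.

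Our homeomorphisms conjugate an expanding map of small Lipschitz constant to a dilation, as in Shub's theorem \cite{Sh}. From Wenger and Young \cite{WY} we take the idea of iterating a cellular map whose derivative is uncontrolled only a bounded number of times along each orbit. See \cite{BGM} for related estimates on simply connected spaces. To remain among diffeomorphisms we adapt the fitted diffeomorphisms of Smale, Shub and Sullivan, together with the use of the Whitney trick in \cite{SS}. Two further difficulties arise. First, the limit is injective only if few sheets of the skeleton pass through each cell, and we arrange this by a random construction. Second, the Whitney trick fails in codimension two, and we replace it there by an iteration on the exponent.
\\

The paper has the following structure. Section 2 introduces the intersection numbers with which we measure $\lambda$-maps. Section 3 turns bounds on these numbers into H\"older homeomorphisms. Theorems \ref{universal}, \ref{main} and \ref{jets} are proved in Sections 4, 5 and 6, respectively. Section 7 contains the proof of a topological statement used in Section 5.

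\section{Preliminaries: cells and intersection numbers}

We take the layers of $G$ to be orthogonal, so that $D\delta_\lambda$ has singular values $\lambda^{w_i}$. Recall that $Q=\sum w_i$ and $d_R\leq d_c\leq Cd_R+C$. Distances, balls and Lipschitz constants refer to $d_R$ unless $d_c$ is mentioned. H\"older conditions refer to $d_c$ in the target.

The letters $\lambda,\mu,\nu$ denote powers of $2$ greater than $1$. A $\lambda$-map is at bounded distance from $\delta_\lambda$, and it descends to a map from $M$ to $M_\lambda:=\delta_\lambda\Gamma\backslash G$, which is a cover of $M$ of degree $\lambda^Q$. Any two $\lambda$-maps are equivariantly homotopic. A \emph{dual $\lambda$-map} is a continuous map $\rho$ with $\rho(\delta_\lambda(\gamma)x)=\gamma\rho(x)$, such as the inverse of a $\lambda$-diffeomorphism. We use both terms also for maps defined on invariant subsets. All choices and isotopies are made equivariantly.

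Given $g_i\in G$ and $t_i\geq0$ with $\sum t_i=1$, the equation $\sum t_i\log(g^{-1}g_i)=0$ can be solved uniquely for $g$, one layer at a time. This \emph{barycenter} is smooth in the data and commutes with left translations. Taking the $t_i$ from a partition of unity at scale $r\leq1$, we obtain the following.
\begin{itemize}
\item[(S)] A $\lambda$-map, or a map from a sphere to $G$, whose oscillation on $r$-balls is at most $C$ lies within distance $C'$ of a smooth $C'/r$-Lipschitz map of the same kind. The constant $C'$ does not depend on $r$ or $\lambda$.
\end{itemize}

Fix a Morse function $f$ on $M$ that equals $k$ at the critical points of index $k$. Fix a descending Morse--Smale gradient flow $P_t$ that has the form $P_t(u,v)=(e^tu,e^{-t}v)$ in Morse charts. We lift these data to $M_\lambda$ and $G$ without changing notation. The unstable manifolds are called \emph{cells}. If $\sigma$ is a $k$-cell, the stable manifold $\sigma^*$ of its center is the \emph{dual cell}, of dimension $n-k$. Cells and dual cells form two CW decompositions, with skeleta $K^k$ and $K_*^k$. Each closed cell or dual cell is a smooth image of a compact manifold with corners of the same dimension, see \cite{Qin}. Moreover $K^k$ is contained in $G\setminus K_*^{n-k-1}$, and this inclusion is a homotopy equivalence.

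Let $C_*$ be the integral cellular chain complex of $G$. It is a free resolution of $\Z$ over $\Z\Gamma$, and up to signs its transpose is the chain complex of the dual decomposition. A \emph{$\lambda$-chain map} is an augmentation preserving chain map $\Phi:C_*\to C_*$ with $\Phi\gamma=\delta_\lambda(\gamma)\Phi$.

\begin{defi}[Transverse maps]
A $\lambda$-map $F$ is \emph{transverse} if, for every $k$, the set $F(K^k)$ misses $K_*^{n-k-1}$, and the restriction of $F$ to each $k$-cell is smooth and transverse to the dual $(n-k)$-cells near their preimage. For $k$-cells $\sigma,\tau$ of $G$ we then put
\[ I_F(\sigma,\tau):=\#\big(\sigma\cap F^{-1}(\tau^*)\big). \]
Transverse dual maps $\rho$ are defined by exchanging the two decompositions, and $I_\rho(\sigma,\tau):=\#(\tau^*\cap\rho^{-1}(\sigma))$.
\end{defi}

These numbers are finite. Counting with signs gives the matrix of a $\lambda$-chain map, denoted by $F_\#$ and by $\rho^!$, respectively. A $\lambda$-diffeomorphism and its inverse have the same signed and unsigned numbers. For a matrix $X$ put
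\[ A(X):=\sup_\sigma\sum_\tau|X(\sigma,\tau)|,\qquad B(X):=\sup_\tau\sum_\sigma|X(\sigma,\tau)|. \]
Both quantities are subadditive and submultiplicative. We write $A_k(F)$ and $B_k(F)$ for their values on $I_F$ in degree $k$. We use the same notation for dual maps, and for the matrix of a homomorphism defined on $C_k$. Thus $A_k$ measures the size of the image of a cell, and $B_k$ measures multiplicity.

As in \cite{WY}, a cellular map is \emph{admissible} if, within each $k$-cell, the preimage of the open $k$-cells consists of finitely many disjoint open discs, each mapped diffeomorphically onto a cell. We use two standard facts, also for dual maps and for simplicial complexes.
\begin{itemize}
\item Precomposing a transverse map with an admissible map gives a transverse map, and the matrices multiply.
\item Every map can be deformed to an admissible one. For a transverse map this can be done without changing the signed and unsigned numbers, and with the image of $K^k$ staying off $K_*^{n-k-1}$.
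\end{itemize}
For the second fact one works by induction on $k$. One spreads a small disc around each intersection point over the corresponding cell, and pushes the rest of the $k$-skeleton into $K^{k-1}$.

\begin{defi}[Realized exponents]\label{realize}
Numbers $(D_k)$, given for some range of $k$, are \emph{realized by diffeomorphisms} if for every $\eps>0$ there are arbitrarily large $\lambda$ and transverse $\lambda$-diffeomorphisms of $G$ with
\[ A_k\leq\lambda^{D_k+\eps}\quad\text{and}\quad B_k\leq\lambda^\eps \]
for all $k$ in that range. Realization by dual maps is defined in the same way.
\end{defi}

The next lemma, a variant of the Federer--Fleming deformation, bounds intersection numbers by volumes.

\begin{lem}\label{counts}
Let $F$ be a smooth $\lambda$-map. There is a diffeomorphism $\psi$ of $M_\lambda$, isotopic to the identity, such that $\psi F$ is transverse and, for every $k$-cell $\tau$,
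\[ \sum_\sigma I_{\psi F}(\sigma,\tau)\leq C\vol_k\big(F|_{\{x\in K^k\,:\,d_R(F(x),\tau^*)\leq1\}}\big). \]
The constant $C$ is independent of $F$ and $\lambda$. In particular, $A_k(\psi F)$ is at most a constant times the volume of $F$ on the $k$-skeleton of $M$. The same holds for piecewise smooth $F$, with $T$ in place of $K$ in the domain.
\end{lem}

\begin{proof}
Choose vector fields $X_1,\dots,X_r$ on $M$ that span every tangent space, each supported in an evenly covered ball. On $M_\lambda$, each $X_i$ lifts to a sum of fields with disjoint supports. Let $\psi_i$ flow along these for independent random times, uniform in $[-t_0,t_0]$, and put $\psi=\psi_r\cdots\psi_1$. If $t_0$ is a small constant, then $\psi$ is uniformly bi-Lipschitz and moves points by at most $1$. Moreover $\psi(x)$ is a uniformly submersive function of the boundedly many times on which it depends.

By Sard's theorem, $\psi F$ is almost surely transverse. By the coarea formula, the expectation of the left side is at most $C\vol_{n-k}(\tau^*)$ times the volume on the right, and $\vol_{n-k}(\tau^*)$ is finite. By Markov's inequality, enlarging $C$ makes the probability of failure at a given $\tau$ smaller than any prescribed constant. The failure at $\tau$ depends only on the times attached to balls near $\tau^*$, so it shares variables with boundedly many other failures. The Lov\'asz Local Lemma \cite{AS} shows that with positive probability there is no failure.
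\end{proof}

The local volumes will be estimated by Yomdin's argument \cite{Yom}. A \emph{$k$-cube} is a smooth map defined on $[0,1]^k$.

\begin{lem}\label{yomdin}
For each $\eps>0$ there is $r$ with the following property. If $u$ is a $k$-cube in $G$, then the part of $\delta_\lambda u$ in any unit ball has $k$-volume at most $C\lambda^\eps$. Here $C$ depends only on $\eps$ and on a bound for the $C^r$ norm of $u$.
\end{lem}

\begin{proof}
We may assume that the ball is centered at $\delta_\lambda z$ with $z$ bounded. In exponential coordinates, the derivatives of $v=\delta_\lambda(z^{-1}u)$ up to order $r$ are bounded by $C\lambda^s$. Cut the domain into at most $C\lambda^\eps$ cubes of side at most $\lambda^{-\eps/k}$. If $(r-1)\eps/k\geq s$, then on each of them $v$ is at bounded $C^1$ distance from a polynomial map of degree less than $r$. By the theorems of Crofton and B\'ezout, the graph of such a polynomial has bounded volume in a bounded set. The graph of $v$ is its image under a shear with bounded displacement and bounded Lipschitz constant. Hence each small cube contributes a bounded amount.
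\end{proof}

\section{Expanding maps and H\"older homeomorphisms}

We begin with a quantitative form of the conjugacy argument of \cite{Sh}.

\begin{lem}\label{shub}
Let $F$ be a $\lambda$-map with $\Lip F\leq\lambda^{1/\alpha}$. Then $h=\lim_N\delta_\lambda^{-N}F^N$ exists, satisfies $hF=\delta_\lambda h$, and descends to a $C^\alpha$ map of $M$ homotopic to the identity. If $F$ is a diffeomorphism with $\Lip F^{-1}\leq1/2$, then $h$ is a homeomorphism with H\"older inverse.
\end{lem}

\begin{proof}
Since $d_c(F,\delta_\lambda)\leq C$, consecutive terms of the sequence are at $d_c$-distance at most $C\lambda^{-N}$. So $h$ exists, commutes with $\Gamma$, and is at bounded distance from the identity. From $\delta_\lambda^Nh=hF^N$ we get
\[ \lambda^{-N}\big(d_R(F^Nx,F^Ny)-C\big)\leq d_c(hx,hy)\leq C\lambda^{-N}\big(d_R(F^Nx,F^Ny)+1\big). \]
Choosing $\lambda^{-N/\alpha}$ comparable to $d_R(x,y)$ gives the H\"older estimate. Under the last hypothesis, take the least $N$ with $2^Nd_R(x,y)\geq C+1$. The left inequality then shows that $h$ is injective with H\"older inverse. Being proper, $h$ is onto by invariance of domain.
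\end{proof}

We now produce such maps from intersection numbers. Put $W_k:=\{f\leq k+\frac12\}$. This is a neighborhood of $K^k$, and we call $W_k\setminus W_{k-1}$ the \emph{$k$-th level}.

\begin{prop}\label{expanding}
Let $\eps,\eta>0$.
\begin{itemize}
\item[i)] Suppose that for arbitrarily large $\lambda$ there are transverse $\lambda$-maps with $A_k\leq\lambda^{k\beta}$ for all $k$. Then for some $\lambda$ there is a $\lambda$-map with Lipschitz constant at most $\lambda^{\beta+\eps}$.
\item[ii)] Suppose that $0=D_0\leq\dots\leq D_n$ are realized by diffeomorphisms, and let $\beta=\max_{k\geq1}D_k/k$. Then for arbitrarily large $\lambda$ there is a $\lambda$-diffeomorphism $\phi$ with
\[ \Lip\phi\leq\lambda^{\beta+\eps},\qquad\Lip\phi^{-1}\leq\eta, \]
such that each $\phi(W_k)\subset M_\lambda$ is covered by $\lambda^{D_k+\eps}$ unit balls.
\end{itemize}
\end{prop}

\begin{proof}
Let $F$ be a transverse $\lambda$-diffeomorphism with $A_k(F)\leq a^k$ and $B_k(F)\leq b$, where $a,b\geq1$. We shall construct a $\lambda$-diffeomorphism $E$ such that, for all $N\geq1$,
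\begin{equation}\label{eq:iterates}
\Lip E^N\leq C_F(Ca)^N,\qquad\Lip E^{-N}\leq C_F(Cb)^N,
\end{equation}
and $E^N(W_k)\subset M_{\lambda^N}$ is covered by $C_FN^C\max_{i\leq k}A_i(F)^N$ unit balls. Here $C$ depends only on $n$, and $C_F$ is independent of $N$.

This gives ii). Indeed, take $F$ from Definition \ref{realize} for a much smaller $\eps'$, with $\lambda^{\eps'}\geq C$. Let $\nu$ be the least power of $2$ above $C_F(Cb)^N/\eta$, and put $\phi=\delta_\nu E^N$. For large $N$ we have $\nu\leq\lambda^{3N\eps'}$. The factor $\delta_\nu$ multiplies Lipschitz constants by at most $\nu^s$ and covering numbers by at most a constant times $\nu^Q$.

\emph{Step 1: a normal form.} Around the center of each $k$-cell $\sigma$ fix a box $Z_\sigma=\{|u|\leq1,|v|\leq1\}\subset\R^k\times\R^{n-k}$ in a rescaled Morse chart. We take the boxes so small that the doubled boxes are disjoint, lie in the interiors of their levels, and meet $K^k$ and $K_*^{n-k}$ only in the coordinate planes. We may also assume that a flow line that leaves a box never enters a box of the same level.

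Replacing $F$ by $P_tFP_t$, we may assume that every intersection point has the form $y_i=(u_i,0)\in Z_\sigma$ and that $F(y_i)=(0,v_i)\in Z_\tau$, with $|u_i|,|v_i|<1$. Let $F^u$ be the first component of $F$ near $y_i$. By transversality, $(u,v)\mapsto(F^u(u,v),v)$ is a local diffeomorphism. Hence the germ of $F$ is a germ preserving $v$ followed by a germ preserving $u$. Up to translations and reflections, each of these extends to a diffeomorphism that preserves the same coordinate and has arbitrarily small support. Composing $F$ on the two sides with their inverses, we achieve
\begin{equation}\label{eq:normal}
F(u,v)=\big(O_i(u-u_i),\ v_i+O_i'v\big)\quad\text{near }y_i,
\end{equation}
with $O_i,O_i'$ orthogonal. The supports, viewed in the target, miss $F(K^{k-1})$ and $K_*^{n-k-1}$. The two diffeomorphisms preserve $\sigma$ and $\tau^*$, respectively. So no intersection number changes.

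\emph{Step 2: flowing.} As $t\to\infty$, the sets $P_t(W_k)$ decrease to $K^k$, and the sets $P_{-t}\{f\geq k-\frac12\}$ decrease to $K_*^{n-k}$. Hence for large $t$ the map $F_1=P_tFP_t$ has the following properties.
\begin{itemize}
\item[(a)] $F_1(W_k)\subset W_k$ for all $k$.
\item[(b)] If $x$ and $F_1x$ lie in the $k$-th level, then $P_tx$ is close to some $y_i$ of degree $k$. Consequently $x$ is close to $K_*^{n-k}$ and $F_1x$ is close to $K^k$. These distances tend to $0$ uniformly as $t\to\infty$.
\item[(c)] If moreover $x\in Z_\sigma$ and $F_1x\in Z_\tau$, then near $x$
\[ F_1(u,v)=\big(e^{2t}O_i(u-e^{-t}u_i),\ e^{-t}v_i+e^{-2t}O_i'v\big). \]
\end{itemize}
Property (c) follows from (b) and \eqref{eq:normal}, because both flow segments stay in their boxes. In (c), the $u$-coordinate of $x$ is within $e^{-2t}$ of $e^{-t}u_i$, and the $v$-coordinate of $F_1x$ is within $e^{-2t}$ of $e^{-t}v_i$.

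\emph{Step 3: rescaling.} For a given $\sigma$ and large $t$, the balls of radius $2e^{-2t}$ around the points $e^{-t}u_i$ are disjoint, and there are at most $a^k$ of them. The unit ball of $\R^k$ contains as many disjoint balls of radius $c/a$, where $c=c(n)\in(0,1)$. Choose a compactly supported isotopy of the open unit ball whose final map $r_\sigma$ takes the latter balls to the former by translations and homotheties. If $k=1$, we match the balls in order. Likewise, let $r'_\tau$ take the at most $b$ balls of radius $2e^{-2t}$ around the points $e^{-t}v_i$ to disjoint balls of radius $c/b$ in the unit ball of $\R^{n-k}$.

Cutting off these isotopies, we obtain diffeomorphisms $R_1,R_2$ supported in the doubled boxes. The map $R_1$ preserves $v$, fixes the points with $|u|\geq1$, and acts by $r_\sigma$ where $|v|\leq1$. The map $R_2$ preserves $u$, fixes the points with $|v|\geq1$, and acts by $r'_\tau$ where $|u|\leq1$. They commute with $\Gamma$ and with $\delta_\lambda\Gamma$, respectively. Put $R=R_1R_2$ and $E=RF_1$. Note that $R$ preserves every level.

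\emph{Step 4: orbits.} Suppose that $x,Ex,E^2x$ lie in the $k$-th level, and let $z=F_1x$. By (b), $z$ is close to $K^k$ and $Rz$ is close to $K_*^{n-k}$. If $z$ were outside the doubled boxes, then $z=Rz$ would be close to the center of a $k$-cell, which is absurd. So $z\in2Z_\tau$ for some $\tau$. The $v$-coordinate of $z$ and the $u$-coordinate of $Rz$ are small. Hence $z$ and $Rz$ both lie in the interior of $Z_\tau$, where $R=r_\tau\times r'_\tau$.

Consider an orbit $x_j=E^jx_0$. Call $j\geq1$ \emph{regular} if $x_{j-1},\dots,x_{j+3}$ lie in one level. By (a), all but at most $4n+1$ times are regular. At a regular time, (c) applies both to $x_j$ and to $x_{j+1}$. The first application places the $v$-coordinate of $F_1x_j$ in a ball where $r'_\tau$ is affine. The second does the same for its $u$-coordinate and $r_\tau$. Therefore, in the coordinates of the boxes,
\[ DE(x_j)=\begin{pmatrix}\frac{2a}{c}O_i&0\\0&\frac{c}{2b}O_i'\end{pmatrix}. \]
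This proves \eqref{eq:iterates}.

For the covering estimate, let $x_0$ range over a bounded fundamental domain in $W_k$. There are at most $(N+1)^{4n+1}$ possibilities for the set of irregular times below $N$. At a regular time in level $i\leq k$, the box of $x_j$ leaves at most $A_i(F)$ possibilities for the box of $x_{j+1}$. At an irregular time, knowing $x_j$ up to bounded distance leaves at most $C_F$ possibilities for a box or a unit ball containing $x_{j+1}$. The estimate follows.

For i), first smooth $F$ without changing it on the cells near the intersection points. In Step 1, straighten $F^u$ as before, and use a cut-off to make the second component of $F$ constant near $y_i$. This gives \eqref{eq:normal} with $O'_i=0$. The rest of the argument, with $R_2$ the identity, gives the first bound in \eqref{eq:iterates}. Then take $\lambda$ and $N$ large.
\end{proof}

\section{Skeleta ruled by horizontal curves}

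In this section we move the skeleta so that they contain a horizontal direction almost everywhere. The tool is a coning construction along horizontal curves. Let $D$ be the closed unit ball of $\R^{n-1}$. A \emph{horn} is a smooth map $e:[0,1]\times D\to G$ with the following properties: the curves $t\mapsto e(t,y)$ are horizontal, $e(0,\cdot)$ is a single point (the \emph{tip}), and $e$ is an injective immersion of $(0,1]\times D$ that misses the tip.

\begin{lem}
Every Carnot group contains a horn.
\end{lem}

\begin{proof}
Let $\mathcal E$ be the subRiemannian exponential map at the identity. It is real analytic, and it has a regular point by \cite{Ag}. Choose a covector $p_0$ of unit speed at which the lowest order Taylor term at $0$ of the Jacobian of $\mathcal E$ does not vanish. Let $p$ range over a small disc of unit speed covectors around $p_0$. Then $e(t,p)=\mathcal E(tp)$ is a local diffeomorphism for $0<t<2t_0$, if $t_0$ is small. Short normal geodesics minimize length, locally uniformly in $p$, see \cite[Chapter 2]{Ri}. So we may assume that $d_c(1,e(t,p))=t$.

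It follows that $d_c(1,\cdot)$ is smooth on the image, and that our curves are integral curves of its horizontal gradient. Two of them that meet do so at the same time, and they agree from then on. After shrinking the disc, $e(t_0,\cdot)$ is injective. Hence $e$ is injective for $0<t\leq t_0$.
\end{proof}

\begin{prop}\label{ruled}
The numbers $D_0=0$ and $D_k=1+w_1+\dots+w_{k-1}$, $1\leq k\leq n$, are realized by diffeomorphisms. In particular, the larger numbers $Q-n+k$ are realized by diffeomorphisms and by dual maps.
\end{prop}

\begin{proof}
Consider finite families of cubes in $M$, of dimensions $1,\dots,n-1$. Call a family \emph{attainable} if it is a $C^\infty$ limit of families of the following kind: for some diffeomorphism $\Psi$ isotopic to the identity, the $k$-cubes cover $\Psi(\sigma)$ for every $k$-cell $\sigma$, $1\leq k<n$. Attainable families exist. Attainability is preserved by $C^\infty$ limits and by diffeomorphisms isotopic to the identity. It is also preserved by \emph{cutting}, that is, by replacing a cube $u$ with finitely many cubes $u\circ a_j$, where the smooth maps $a_j:[0,1]^k\to[0,1]^k$ have images that cover the domain.

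Call a cube \emph{ruled} if at every point its differential sends some nonzero vector to a horizontal vector, possibly zero. Cutting preserves this property. We claim that some attainable family consists of ruled cubes.

By dilating and translating we find finitely many horns in $M$ whose \emph{cores} $e\{t>0,\ t+|y|^2<\frac12\}$ cover $M$. They still do so after small translations. We treat these horns one after the other. Given an attainable family, translate the next horn slightly so that its tip lies on no cube. Choose $c\in(\frac12,1)$ so that $0$ is a regular value of $g=c-t-|y|^2$ on all faces of all cubes. After cutting and rescaling the domains, each cube is of one of three types: it misses $\{g\geq0\}$, it lies in $\{g>0\}$, or it has $g$ as its first coordinate, with $0$ inside the range of that coordinate.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $\eta>0$ consider the map
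\[ (t,y)\longmapsto\Big(t\big(1-(1-\eta)\chi(g/\eta)\big),\ y\Big). \]
Its first component has positive derivative in $t$, and the map is the identity where $g\leq0$. After a modification near the tip, away from the cubes, it is a diffeomorphism of $M$ isotopic to the identity. Apply it to the family, cut the cubes of the third type at $g=0$ and $g=\eta$, and rescale the pieces affinely.

As $\eta\to0$, all pieces converge in $C^\infty$. Those that miss $\{g>0\}$ are unchanged. Those in $\{g\geq\eta\}$ converge to the tip. The middle pieces converge to cubes of the form
\[ (r,z)\longmapsto e\big(t(z)(1-\chi(r)),\,y(z)\big), \]
whose $r$-lines are horizontal. So each cube of the new attainable family either is ruled, or is a piece of an old cube and misses the core. After the last horn all cubes are ruled, and the claim is proved.

For a ruled $k$-cube $u$ we have $\vol_k(\delta_\lambda u)\leq\lambda^{D_k}\vol_k(u)$. Given $\lambda$, choose a sufficiently close approximating family and its diffeomorphism $\Psi$. Then $\delta_\lambda\Psi$ has volume at most $C\lambda^{D_k}$ on each $k$-cell. By Lemma \ref{yomdin}, at most $C\lambda^\eps$ of this volume lies in any unit ball of $M_\lambda$. Both bounds are trivial for $k=0$, and for $k=n$ since $D_n=Q$. Now apply Lemma \ref{counts}.
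\end{proof}

The matching upper bounds come from a dimension argument in the manner of Gromov and Pansu \cite{Gr}.

\begin{lem}\label{upper}
Let $S\subset G$ be a connected subgroup of codimension $k\geq1$ that is invariant under dilations. Let $w$ be the sum of the weights of $G$ minus the sum of those of $S$. Then $\alpha(G)\leq k/w$, and for $\alpha>k/w$ no $C^\alpha$ map of $M$ is homotopic to the identity.
\end{lem}

\begin{proof}
Let $\pi:G\to G/S$ be the projection. With respect to the invariant measure on $G/S$, the image of a $d_c$-ball of radius $r$ has measure $Cr^w$. Let $u$ be a $C^\alpha$ map from a $k$-disc to $G$, with $\alpha w>k$. The image of $\pi u$ is covered by $Cr^{-k}$ sets of measure $Cr^{\alpha w}$, so it is a null set. If $\iota$ is a smooth section of $\pi$ over a small disc, it follows by degree theory that $\iota$ is not a uniform limit of $C^\alpha$ maps.

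A local $C^\alpha$ homeomorphism $h$ would give such approximations $h\circ v$, where $\iota$ is chosen in the image of $h$ and $v$ is a smooth approximation of $h^{-1}\iota$. The equivariant lift $h$ of a $C^\alpha$ map homotopic to the identity would give the approximations $\delta_\lambda^{-1}h\delta_\lambda\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Proposition \ref{ruled}, Proposition \ref{expanding} and Lemma \ref{shub} give homeomorphisms of $M$ with every exponent below the right side of \eqref{eq:universal}. They are homotopic to the identity and have H\"older inverses. A graded abelian ideal of codimension one has weights $w_1,\dots,w_{n-1}$. Deleting the first $k-1$ vectors from a graded basis of it leaves a subalgebra, to which Lemma \ref{upper} applies with $w=1+w_1+\dots+w_{k-1}$.
\end{proof}

\section{From H\"older maps to H\"older homeomorphisms}

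We first settle the problem for maps. For general groups the resulting maps need not be injective, but they allow us to fill H\"older spheres.

\begin{lem}\label{maps}
If some $C^\alpha$ map of $M$ is homotopic to the identity, then $\alpha\leq1/\beta(M)$. Conversely, let $\alpha<1/\beta(M)$. Then such a map exists. Moreover, every $C^\alpha$ map $u:S^{k-1}\to G$, $k\leq n$, extends to the $k$-ball with its H\"older constant multiplied by at most a fixed factor.
\end{lem}

\begin{proof}
If $h$ is the equivariant lift of such a map, then (S) applied to $\delta_\lambda h$ gives smooth $\lambda$-maps with Lipschitz constant $C\lambda^{1/\alpha}$. Hence $\beta(M)\leq1/\alpha$.

Let $\alpha<1/\beta(M)$. Apply Lemma \ref{counts} to the maps in the definition of $\beta(M)$, and precompose with a fixed equivariant admissible map from $K$ to $T$. Proposition \ref{expanding}~i) then gives a $\lambda$-map $F$ with $\Lip F\leq L:=\lambda^{1/\alpha}$. Let $h$ be the $C^\alpha$ map of Lemma \ref{shub}.

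To extend $u$, normalize its H\"older constant to $1$ by a dilation. By (S) there are $CL^j$-Lipschitz maps $u_j$ within distance $C$ of $\delta_\lambda^ju$, and we may take $u_0$ constant. The maps $Fu_j$ and $u_{j+1}$ are at bounded distance. Barycenters therefore give a $CL^j$-Lipschitz map $U_j$ on $S^{k-1}\times[L^{-j-1},L^{-j}]$ that equals $u_{j+1}$ at the left end and $Fu_j$ at the right end. Put
\[ \bar u=\delta_\lambda^{-j-1}hU_j\quad\text{on }S^{k-1}\times[L^{-j-1},L^{-j}],\qquad\bar u(\cdot,0)=u. \]
The pieces agree because $hF=\delta_\lambda h$. We have $d_c(\bar u(y,t),u(y))\leq Ct^\alpha$, and $\bar u$ has bounded H\"older constant on the ball of radius $t/2$ around $(y,t)$. These two facts bound the H\"older constant of $\bar u$ on $S^{k-1}\times[0,1]$. Since $\bar u(\cdot,1)$ is constant, we can place $\bar u$ on a collar of the ball and extend it by a constant.
\end{proof}

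For the rest of this section fix $\beta>\beta(M)$. Lemma \ref{maps} and Lemma \ref{upper}, applied to a horizontal line, give
\begin{equation}\label{eq:top}
(n-1)\beta>Q-1,\qquad\text{hence}\qquad\beta>1,\quad n\beta>Q.
\end{equation}
The definition of $\beta(M)$ gives no control on multiplicities. We gain this control by moving vertices at random on every scale.

\begin{lem}\label{random}
Let $\kappa$ be an integer with $\kappa\beta<Q$, let $\lambda$ be sufficiently large, and let $\Delta$ be a $\lambda$-chain map. For every $N\geq1$ there are an admissible $\lambda^N$-map $F:K^\kappa\to K^\kappa$ and equivariant homomorphisms $H:C_k\to C_{k+1}$, $k\leq\kappa$, such that in all degrees $k\leq\kappa$
\begin{gather*}
F_\#=\Delta^N+\partial H+H\partial,\qquad A_k(F)\leq C\lambda^{Nk\beta},\qquad B_k(F)\leq CN,\\
A_k(H)\leq CN\max\{\lambda^{k\beta},A_{k+1}(\Delta)\}^N,\qquad B_k(H)\leq CN^2\max\{1,B_{k+1}(\Delta)\}^N.
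\end{gather*}
Moreover, $H\sigma$ is supported within $d_c$-distance $C\lambda^N$ of $\delta_\lambda^N\sigma$. The constant $C$ does not depend on $N$.
\end{lem}

\begin{proof}
Choose $\alpha$ with $1/\beta<\alpha<1/\beta(M)$. By Lemma \ref{maps} and induction on $k\leq\kappa$, we can assign to each tuple in $G^{k+1}$ a $C^\alpha$ simplex $[g_0,\dots,g_k]$ with these vertices and with H\"older constant at most $C\max d_c(g_i,g_j)$. The assignment is compatible with faces. By making the choice for $g_0=1$ and translating, we make it commute with left translations. Fix also a $\Gamma$-equivariant rounding map $q:G\to\Gamma$ at bounded distance from the identity.

Let $L=\lfloor\lambda^\beta\rfloor$. Let $Y_0\subset G$ be the $\kappa$-skeleton of $T$, with an invariant ordering of the vertices of each simplex. Let $Y_j$ be its $L^j$-fold edgewise (Freudenthal) subdivision. Each $k$-simplex of $Y_j$ consists of $L^k$ simplices of $Y_{j+1}$, of relative diameter at most $C/L$, and the valences are uniformly bounded.

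\emph{Step 1: vertex maps.} We construct maps $f_j$ from the vertices of $Y_j$ to $\Gamma$ such that $f_j(\gamma v)=\delta_\lambda^j(\gamma)f_j(v)$, adjacent vertices have images at $d_c$-distance at most $\ell$, and
\begin{equation}\label{eq:occupancy}
m_j:=\max_\gamma\#f_j^{-1}(\gamma)\leq C_\lambda(j+1).
\end{equation}
In this step $\ell$ and $C$ do not depend on $\lambda$ or $j$.

Put $f_0=q$. Let $\Xi$ be the set of the $\lambda^Q$ points of $\delta_\lambda^{-1}\Gamma$ in a fixed bounded fundamental domain of $\Gamma$. Given $f_j$, choose $\xi_v\in\Xi$ uniformly at random, independently for each $\Gamma$-orbit of vertices, and put $g_v=f_j(v)\xi_v$. For a vertex $w$ of $Y_{j+1}$ in the simplex $(v_0,\dots,v_k)$ of $Y_j$ define
\[ f_{j+1}(w)=q\big(\delta_\lambda[g_{v_0},\dots,g_{v_k}](w)\big). \]
Adjacent vertices then have images at distance at most $C\lambda L^{-\alpha}(\ell+C)+C$. Since $\alpha\beta>1$, this is at most $\ell$ if $\ell$ is a large constant and $\lambda$ is large.

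Fix $\gamma\in\Gamma$. The tuple $(g_{v_0},\dots,g_{v_k})$ takes $\lambda^{Q(k+1)}$ equally likely values. The relative positions $g_{v_0}^{-1}g_{v_i}$ lie in a bounded part of $\delta_\lambda^{-1}\Gamma$, so they take at most $C\lambda^{Qk}$ values. Once they are fixed, $f_{j+1}(w)$ equals $\delta_\lambda(g_{v_0})$ times a fixed element. Hence $f_{j+1}(w)=\gamma$ has probability at most $C\lambda^{-Q}$.

Only simplices of $Y_j$ whose $f_j$-values are within bounded distance of $\delta_\lambda^{-1}\gamma$ can contribute to $f_{j+1}^{-1}(\gamma)$. There are at most $Cm_j$ of them. Each contributes at most $CL^\kappa$ vertices, and at most $CL^\kappa\lambda^{-Q}$ in expectation. Since $f_j$ is injective on each orbit, each of these simplices shares a random variable with boundedly many of the others. So they split into boundedly many independent families.

By Chernoff's inequality, a sum of independent variables with values in $[0,b]$ exceeds $t$ with probability at most $2^{-t/b}$, provided that $t$ is at least six times its mean. Modulo $\delta_\lambda^{j+1}\Gamma$ there are $\lambda^{Q(j+1)}$ choices of $\gamma$. A union bound therefore gives an outcome with
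\[ m_{j+1}\leq CL^\kappa\lambda^{-Q}m_j+C_\lambda(j+1). \]
Since $\kappa\beta<Q$, the coefficient of $m_j$ is at most $1/2$ for large $\lambda$. This proves \eqref{eq:occupancy}.

\emph{Step 2: the map and the homotopy.} Constants may now depend on $\lambda$ and $\Delta$. For each tuple in $\Gamma^{k+1}$, $k\leq\kappa$, choose an admissible map from the $k$-simplex to $K^k$, equivariantly and compatibly with faces. Then $f_j$ defines an admissible map $\hat f_j:Y_j\to K^\kappa$. Only finitely many tuples occur up to translation. Fix an equivariant admissible map $c:K^\kappa\to Y_0$, and put $F=\hat f_Nc$. Then $A_k(F)\leq CL^{Nk}$ and $B_k(F)\leq Cm_N$.

Let $S$ denote subdivision of chains. The chain maps $(\hat f_{j+1})_\#S$ and $\Delta(\hat f_j)_\#$ send a simplex of $Y_j$ with vertex $v$ to chains of bounded norm, at bounded distance from $\delta_\lambda f_j(v)$. Up to translation there are only finitely many cycles of given norm and diameter, and the augmented complex $C_*$ is acyclic. By induction on the degree, the two maps are therefore joined by an equivariant chain homotopy $H_j$ with the same two properties, uniformly in $j$. Thus $A_k(H_j)\leq C$ and $B_k(H_j)\leq Cm_j$. Let $H'$ be a fixed chain homotopy from the identity to $(\hat f_0c)_\#$. Telescoping shows that
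\[ H=\Delta^NH'+\sum_{j=0}^{N-1}\Delta^{N-1-j}H_jS^jc_\# \]
satisfies the required identity. The bounds follow from $A_k(S^j)=L^{jk}$ and $B_k(S^j)=1$. The statement on supports follows by summing a geometric series.
\end{proof}

To pass from chains to diffeomorphisms we use the following topological fact. Its proof is postponed to Section 7.

\begin{prop}\label{whitney}
Let $n\geq5$ and let $\Phi$ be a $\lambda$-chain map. Let $F:K^2\to G$ be a transverse $\lambda$-map whose signed intersection numbers are those of $\Phi$ in degrees $k\leq2$. Let $\rho:K_*^2\to G$ be a transverse dual $\lambda$-map whose signed intersection numbers are those of $\Phi$ in degrees $k\geq n-2$. Then there is a transverse $\lambda$-diffeomorphism $\phi$ such that, in degree $k$,
\[ I_\phi=\begin{cases}I_F&\text{if }k\leq2,\\ |\Phi|&\text{if }3\leq k\leq n-3,\\ I_\rho&\text{if }k\geq n-2.\end{cases} \]
\end{prop}

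Here $|\Phi|$ is the matrix of absolute values. The proposition lets us improve the low degrees without spoiling the high ones.

\begin{lem}\label{combine}
Let $2\leq\kappa\leq n-3$ and $\kappa\beta<Q$. Suppose that $(D_k)_{k>\kappa}$ is realized by dual maps, and that $D_{\kappa+1}\geq\kappa\beta$. Then $(0,\beta,\dots,\kappa\beta,D_{\kappa+1},\dots,D_n)$ is realized by diffeomorphisms.
\end{lem}

\begin{proof}
Given $\eps$, take a dual $\lambda$-map $\rho$ as in Definition \ref{realize}, with $\lambda$ large, and make it admissible. Apply Lemma \ref{random} to $\Delta=\rho^!$. Extend $H$ by zero above degree $\kappa$, and put $\Phi=\Delta^N+\partial H+H\partial$. Then $\Phi$ equals $F_\#$ up to degree $\kappa$, equals $\Delta^N+H\partial$ in degree $\kappa+1$, and equals $\Delta^N$ above. For large $N$, both $F$ and $\Phi$ satisfy the required bounds, with $\lambda^N$ and $2\eps$ in place of $\lambda$ and $\eps$.

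If $\kappa<n-3$, apply Proposition \ref{whitney} to $\Phi$, $F$ and $\rho^N$. If $\kappa=n-3$, we first modify $\rho^N$ on the dual $2$-cells. Fix admissible representatives of the attaching spheres of the dual $3$-cells $\sigma^*$. To the map on a dual $2$-cell $\tau^*$ add, for each $\sigma$, $|H(\sigma,\tau)|$ suitably oriented copies of this sphere, connected by paths in $K_*^1$. This adds $H\partial$ to the signed matrix. It increases $A_{n-2}$ by at most $CA_\kappa(H)$ and $B_{n-2}$ by at most $CB_\kappa(H)$. Now Proposition \ref{whitney} applies.
\end{proof}

Degree $n-2$ remains. The complement of $K^{n-2}$ has a free fundamental group, so algebraic cancellation does not suffice there. Away from $K^{n-3}$, however, the local fundamental groups are cyclic. If the part near $K^{n-3}$ is already small, this is enough to lower the exponent by a definite amount.

\begin{lem}\label{codimtwo}
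Let $n\geq5$ and $(n-2)\beta<D\leq Q-2$. Suppose that diffeomorphisms realize $D_{n-2}=D$ together with $D_k=k\beta$ for all $k\neq n-2$. Then dual maps realize, in degrees $n-2$, $n-1$ and $n$, the exponents
\[ D'=\frac{QD+(n-2)\beta}{Q+1},\qquad(n-1)\beta,\qquad n\beta. \]
\end{lem}

\begin{proof}
Fix $\eps>0$. In this proof $X\preceq Y$ means that $X\leq\lambda^{C\eps}Y$ for large $\lambda$, with $C$ independent of $\eps$. Let $O=\{f<n-3+\frac14\}$, a neighborhood of $K^{n-3}$. Choose $\eta$ so small that every ball of radius $10\eta$ centered on $K^{n-2}\setminus O$ meets $K^{n-2}$ in an unknotted disc contained in a single cell.

\emph{The fine scale.} By Proposition \ref{ruled} there is an admissible dual $\lambda_0$-map $\rho_0$ with $A_k\leq\lambda_0^{Q-n+k+\eps}$ and $B_k\leq\lambda_0^\eps$, where $\lambda_0$ is large enough for Lemma \ref{random} with $\kappa=n-2$. Put $\Delta=\rho_0^!$ and $\mu=\lambda_0^N$, and let $F$ and $H$ be given by that lemma. The map $\rho_0^N$ is at bounded distance from $\delta_\mu^{-1}$, uniformly in $N$. Hence there is $C_1$, independent of $N$, with two properties. The $\rho_0^N$-image of a closed dual cell has diameter at most $C_1$. If a cell $\upsilon$ occurs in $H\tau$, then $\rho_0^N(\overline{\upsilon^*})\cup\tau^*$ has diameter at most $C_1$.

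\emph{The coarse scale.} Let $\eta'$ be much smaller than $\eta/C_1$. The numbers $D_k$ increase, by \eqref{eq:top}. So Proposition \ref{expanding}~ii) gives, for arbitrarily large $\lambda$, a $\lambda$-diffeomorphism $\phi$ with $\Lip\phi^{-1}\leq\eta'$ such that $\phi(W_k)$ is covered by $\lambda^{D_k+\eps}$ unit balls. Choose $N$ so that $\mu\leq\lambda^{1/Q}<\lambda_0\mu$.

Approximate $\phi^{-1}$ within $C\eta'$ by a transverse dual $\lambda$-map $\rho$ as follows. Send each dual vertex to a nearby point of a fixed invariant $\eta'$-net that misses $K^{n-1}$. Extend cell by cell with transverse maps of small image, chosen once for each type of cell and each boundary map up to translation. The number of choices that occur is bounded independently of $\lambda$, so $B_k(\rho)\preceq1$.

If $\rho(\tau^*)$ meets $K^k$, then $\tau^*$ meets $\phi(W_k)$. Hence $A_k(\rho)\preceq\lambda^{D_k}$. Call an $(n-2)$-cell $\tau$ \emph{bad} if $\rho(\tau^*)$ meets $O$, and \emph{good} otherwise. The dual of a bad cell meets $\phi(W_{n-3})$, so the number of bad cells in $M_\lambda$ is $\preceq\lambda^{(n-3)\beta}$. For an $(n-2)$-cell $\sigma$, split $\rho^!\sigma=x_\sigma+y_\sigma$ into its good part $x_\sigma$ and its bad part $y_\sigma$. Since $\partial x_\sigma=\rho^!\partial\sigma-\partial y_\sigma$, the $\ell^1$ norms satisfy
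\begin{equation}\label{eq:goodbad}
\|x_\sigma\|\preceq\lambda^D,\qquad\|y_\sigma\|+\|\partial x_\sigma\|\preceq\lambda^{(n-3)\beta}.
\end{equation}

\emph{The modification.} We alter the dual $\lambda\mu$-map $\rho\rho_0^N$ on $K_*^2$. View the $(n-1)$-chain $Hx_\sigma$ as an integer valued function on dual edges. If it is nonzero on an edge, then the image of that edge is within $\eta$ of $\sigma\setminus O$. Insert in the image of the edge that many meridians of $\sigma$, counted with sign, each of diameter at most $3\eta$. The meridians are based at points of the net, so we can take them from a finite list up to translation. Each then meets $K^{n-1}$ transversally in boundedly many points.

Consider a closed dual $2$-cell $\overline{\upsilon^*}$ whose original image comes within $\eta$ of $\sigma\setminus O$, for some $\sigma$. Its new boundary lies in one of the balls of radius $10\eta$ above. With the proper orientation of the meridians, its winding number around $\sigma$ is the coefficient of $\upsilon$ in
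\begin{equation}\label{eq:winding}
\Delta^N\rho^!\sigma+\partial Hx_\sigma=F_\#x_\sigma+\Delta^Ny_\sigma-H\partial x_\sigma.
\end{equation}
The complement of $\sigma$ in the ball has fundamental group $\Z$. So we can fill the new boundary inside the ball by a disc whose number of intersections with $K^{n-2}$ is the absolute value of this coefficient.

All other dual $2$-cells have unchanged boundary, and we leave them alone. Their intersections with $K^{n-2}$ lie in $O$, so they factor through the duals of bad cells. Finally, extend the new map in any way to a transverse dual $\lambda\mu$-map $\tilde\rho$ of $G$.

Since $B_{n-2}(H)\preceq1$, the construction and the left side of \eqref{eq:winding} give $B_k(\tilde\rho)\preceq1$ for $k\geq n-2$. The right side of \eqref{eq:winding}, together with \eqref{eq:goodbad}, gives
\[ A_{n-2}(\tilde\rho)\preceq\lambda^D\mu^{(n-2)\beta}+\lambda^{(n-3)\beta}\mu^{Q-2}\preceq(\lambda\mu)^{D'}. \]
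Here the second summand is at most $\lambda^{(n-3)\beta+1}\leq\lambda^D$. Counting the original edges and the inserted meridians, and using \eqref{eq:top}, we get
\[ A_{n-1}(\tilde\rho)\preceq\big(\lambda^{(n-1)\beta}+\lambda^D\big)\mu^{Q-1}\preceq(\lambda\mu)^{(n-1)\beta}. \]
Lastly $A_n(\tilde\rho)\leq C(\lambda\mu)^Q$, and $Q<n\beta$.
\end{proof}

We can now put the results of this section together.

\begin{proof}[Proof of Theorem \ref{main}]
Part ii) is contained in Lemma \ref{maps}. For i), suppose first that $n\leq4$. Then $G$ is abelian, the first Heisenberg group, its product with $\R$, or the Engel group. Each has a graded abelian ideal of codimension one. By Lemmas \ref{maps} and \ref{upper}, $1/\beta(M)$ is at most the right side of \eqref{eq:universal}. So the homeomorphisms were constructed in the proof of Theorem \ref{universal}.

Let $n\geq5$. By Proposition \ref{expanding} and Lemma \ref{shub}, it suffices to realize $(k\beta)_{0\leq k\leq n}$ by diffeomorphisms, for $\beta>\beta(M)$ arbitrarily close to $\beta(M)$. The dilations show that $\beta(M)\leq s$. Also $2s<Q$, because $Q\geq\max\{5,1+s(s+1)/2\}$. So we may assume that $2\beta<Q$.

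Let $\kappa\geq2$ be the largest integer with $\kappa\leq n-3$ and $\kappa\beta<Q$. By this choice and \eqref{eq:top}, we have $Q-n+k\leq k\beta$ for all $k>\kappa$ other than $n-2$. Proposition \ref{ruled} and Lemma \ref{combine} show that diffeomorphisms realize $D_k=k\beta$ for $k\neq n-2$, together with
\[ D_{n-2}=\max\{(n-2)\beta,\ Q-2\}. \]
If $D_{n-2}>(n-2)\beta$, then $\kappa=n-3$. In that case Lemma \ref{codimtwo}, followed by Lemma \ref{combine}, multiplies the excess $D_{n-2}-(n-2)\beta$ by $Q/(Q+1)$ and keeps the other exponents. By repetition the excess becomes arbitrarily small, which is all that Definition \ref{realize} requires.
\end{proof}

\section{The exponent of jet spaces}

Let $V$ be the space of polynomial maps $\R^d\to\R^p$ of degree at most $m$. The jet space $G=J^m(\R^d,\R^p)$ is $\R^d\times V$ with
\[ (a,q)(x,v)=\big(a+x,\ q+v(\cdot-a)\big),\qquad\delta_t(x,v)=\big(tx,\ t^{m+1}v(\cdot/t)\big). \]
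The factor $\R^d$ has weight $1$, and a monomial of degree $i$ has weight $m+1-i$. So the weights of the abelian subgroup $V$ are $w_1,\dots,w_{n-d}$. The points with integer coordinates and coefficients form a lattice $\Gamma$ with $\delta_2\Gamma\subset\Gamma$.

For a smooth map $g:\R^d\to\R^p$, let $jg(x)$ be the pair formed by $x$ and the Taylor polynomial of $g$ at $x$ of order $m$. The map $jg:\R^d\to G$ is horizontal. Left translation by $(a,q)$ takes $jg(x)$ to $j(q+g(\cdot-a))(x+a)$, so $\Gamma$ acts compatibly on smooth maps.

\begin{proof}[Proof of Theorem \ref{jets}]
Deleting the first $j$ vectors from a graded basis of $V$ leaves a subgroup of codimension $d+j$. Lemma \ref{upper} gives the upper bound. By Theorem \ref{main}, it remains to prove that
\begin{equation}\label{eq:jetbeta}
\beta(M)\leq\max_{0\leq j\leq n-d}\frac{d+w_1+\dots+w_j}{d+j}.
\end{equation}

We construct a piecewise smooth $\Gamma$-equivariant map $\Psi:G\to G$. On the $d$-skeleton of $T$ we follow Young \cite{You}. Placing the vertices generically gives an equivariant map $x$ from this skeleton to $\R^d$ that is affine and injective on each simplex. By induction on dimension choose, equivariantly, a smooth map $g_\sigma:\R^d\to\R^p$ for each simplex $\sigma$, such that $g_\sigma=g_\tau$ near $x(\tau)$ for every face $\tau$ of $\sigma$. The prescribed germs are compatible because $x$ is injective on $\sigma$, so a partition of unity produces $g_\sigma$. Put $\Psi=jg_\sigma\circ x$ on $\sigma$. This map is horizontal.

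For $k>d$, take one $k$-simplex $\sigma$ in each orbit. Define $\Psi$ on a collar $\partial\sigma\times[0,1]$ by $(y,t)\mapsto\delta_{1-t}\Psi(y)$, and let it be constant on the rest of $\sigma$. Dilations preserve horizontal vectors. By induction, at almost every point of a $k$-simplex, $D\Psi$ maps a subspace of dimension $\min\{k,d\}$ to horizontal vectors.

Therefore the volume of the $\lambda$-map $\delta_\lambda\Psi$ on a $k$-simplex is at most $C\lambda^k$ if $k\leq d$, and at most $C\lambda^{d+w_1+\dots+w_j}$ if $k=d+j$. This proves \eqref{eq:jetbeta}.
\end{proof}

\section{On the realization of chain maps by diffeomorphisms}

It remains to prove Proposition \ref{whitney}. No metric estimate enters here. In the middle degrees the argument is that of Shub and Sullivan \cite{SS}, carried out in the universal cover. At the two ends we use the following consequence of general position.

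\begin{lem}\label{twoskeleton}
Let $n\geq5$, let $\phi:M\to M_\lambda$ be a diffeomorphism, and let $U\subset M_\lambda$ be open. Suppose that $\phi|_{K^2}$ is homotopic within $U$ to a transverse map $F$. Then an isotopy with compact support in $U$ makes $\phi|_{K^2}$ transverse, with the same signed and unsigned intersection numbers as $F$. The numbers are computed in $G$, with the lifts related by the homotopy. The same holds for $\phi^{-1}$, $K_*^2$ and a transverse dual map.
\end{lem}

\begin{proof}
For $k=0,1,2$ in turn we achieve $\phi=F$ on $K^k$. We allow isotopies of $\phi$, and changes of $F$ that preserve its intersection numbers. A homotopy of $F|_{K^k}$ that keeps each $K^i$ off $K_*^{n-i-1}$ extends to the higher cells, by collars, without changing their numbers.

Assume that the homotopy from $\phi$ to $F$ is stationary on $K^{k-1}$. By cutting off the time parameter, make it stationary near $K^{k-1}$ in $K^k$. This changes $F$ only near $F(K^{k-1})$, hence away from $K_*^{n-k}$. We now have a compactly supported homotopy of the manifold $K^k\setminus K^{k-1}$. Make it smooth and generic. Since $2k<n$, it misses $\phi(K^{k-1})$ and ends in an embedding.

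If $2k+1<n$, this homotopy is an isotopy, and we extend it to an ambient isotopy with compact support in $U\setminus\phi(K^{k-1})$. Since $\phi$ has followed the homotopy on $K^k$, the new $\phi$ is homotopic to $F$ relative to $K^k$.

The only remaining case is $k=2$, $n=5$. The generic homotopy is then an isotopy except for finitely many crossings of two sheets. A crossing can be undone by pushing a thin finger of one sheet through the other along a short arc. Carry these arcs forward with the subsequent isotopies, keeping them disjoint and away from the later crossings. We find that $\phi|_{K^2}$ is ambient isotopic to the result of finger moves on $F$ along finitely many arcs. By general position the arcs miss $K_*^{n-2}$, and so do sufficiently thin fingers. Hence the intersection numbers are those of $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{whitney}]
Start with $\phi=\delta_\lambda$. Lemma \ref{twoskeleton}, with $U=M_\lambda$, settles the degrees $k\leq2$. Whenever necessary we perturb $\phi$ to be transverse in all degrees. A $C^1$-small perturbation does not affect the degrees already settled.

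\emph{Degrees $3\leq k\leq n-3$.} Suppose that the lower degrees are settled, with $\phi_\#=\Phi$ there. For a $k$-cell $\sigma$, the chain $\Phi\sigma-\phi_\#\sigma$ is a cycle, hence a sum of boundaries $\pm\partial\upsilon$ of $(k+1)$-cells. For each summand take a small $(k+1)$-disc that crosses $\upsilon^*$ once and misses $\phi(K^k)$. Join its boundary sphere to $\phi(\sigma)$ by a thin tube along a generic arc in $G$, and project to $M_\lambda$. The connected sum is obtained from $\phi(\sigma)$ by an isotopy of $M_\lambda$ supported away from the rest of $\phi(K^k)$. It changes $\phi_\#\sigma$ by $\partial\upsilon$, with either sign as we wish. In this way we achieve $\phi_\#=\Phi$ in degree $k$.

Suppose now that $\phi(\sigma)$ and $\tau^*$ meet in $G$ at two points of opposite sign. Join these points by an arc in each of the two cells, avoiding the other intersection points. The resulting loop projects to a null-homotopic loop in $M_\lambda$. Both $\phi(K^k)$ and $K_*^{n-k}$ have codimension at least $3$, so the loop bounds an embedded disc whose interior misses them. The Whitney trick \cite[Theorem 6.6]{Mi} removes the pair by an isotopy supported near this disc, and creates no new intersections. The support misses $\phi(K^{k-1})$ and $K_*^{n-k-1}$. After finitely many such moves, $I_\phi=|\Phi|$ in degree $k$.

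\emph{Degrees $k\geq n-2$.} Both $\phi^{-1}$ and $\rho$ map $K_*^2$ into $\Omega=G\setminus K^{n-3}$. We claim that they are equivariantly homotopic within $\Omega$. Deform both, within $\Omega$, to admissible maps $\rho_0,\rho_1:K_*^2\to K_*^2$. The chain maps $\phi_\#$ and $\Phi$ agree up to degree $n-3$. Since $C_*$ is a free resolution, they are joined by an equivariant chain homotopy that vanishes on $C_k$ for $k\leq n-3$. Its transpose is a chain homotopy $J$ between the maps induced by $\rho_0$ and $\rho_1$ on the chains of $K_*^2$, and $J$ vanishes on dual $2$-cells.

The complex $K_*^2\subset G$ is simply connected. By the Hurewicz theorem, its second homotopy group is its group of $2$-cycles. For a dual vertex $v$, choose an edge path from $\rho_0v$ to $\rho_1v$ whose chain is $Jv$. For a dual edge $e$, fill the resulting loop by a disc, and add a sphere so that the chain of the disc is $Je$. For a dual $2$-cell $\tau^*$, the obstruction to extending the homotopy is a sphere whose chain is
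\[ (\rho_1)_\#\tau^*-(\rho_0)_\#\tau^*-J\partial\tau^*=0. \]
This sphere is null-homotopic, which proves the claim.

Finally apply the dual form of Lemma \ref{twoskeleton} with $U=M\setminus K^{n-3}$. It gives $I_\phi=I_\rho$ in the top three degrees. The isotopy is supported away from $K^{n-3}$, so the lower degrees are unchanged.
\end{proof}

\end{document}
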